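# Whitney extension for horizontal maps from $\mathbb R^k$ into the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1\le k\le n$ we characterize the first-order jets on a closed subset of $\mathbb R^k$ that extend to horizontal $C^1$ maps $\mathbb R^k\to\mathbb H^n$. This answers a question of Hajłasz, previously answered for $k=1$. No assumption is made on the rank of the jet. We also obtain sharp estimates for the modulus of continuity of the derivative, a $C^1$ Lusin theorem, the equivalence of two notions of low-dimensional rectifiability, and approximation of $C^1$, Lipschitz and Sobolev horizontal maps by smooth horizontal maps. The extension and Lusin theorems fail for every $k>n$.

## 1. Introduction

### Setting

Write $z=(q,p)\in\mathbb R^n\times\mathbb R^n$ and $\Omega(z,z')=p\cdot q'-q\cdot p'$. The Heisenberg group $\mathbb H^n$ is $\mathbb R^{2n}\times\mathbb R$ with the product and left-invariant contact form
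$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\Omega(z,z')\big),\qquad \theta=dt-\tfrac12\Omega(z,dz).$$
Its dilations are $\delta_s(z,t)=(sz,s^2t)$. We use the metric $d(g,g')=\|g^{-1}g'\|$, where $\|(z,t)\|=\max\{|z|,|t|^{1/2}\}$. It is bi-Lipschitz equivalent to the Carnot–Carathéodory metric.

A $C^1$ map $F=(z,t)$ into $\mathbb H^n$ is *horizontal* if $F^*\theta=0$. We write $D_HF=Dz$. Let $\mathcal I$ be the set of linear maps $L:\mathbb R^k\to\mathbb R^{2n}$ with $\Omega(Lv,Lv')=0$ for all $v,v'$. If $F$ is horizontal, then $D_HF$ takes values in $\mathcal I$ (Lemma 2.1).

A *jet* on $K\subset\mathbb R^k$ is a pair of maps $f:K\to\mathbb H^n$ and $L:K\to\mathcal I$. Its Taylor map at $a\in K$ is
$$A_a(x)=f(a)\cdot(L_a(x-a),0).$$
An *extension* of the jet is a horizontal $C^1$ map $F:\mathbb R^k\to\mathbb H^n$ with $F=f$ and $D_HF=L$ on $K$.

### Previous results

In 2013 Hajłasz asked for necessary and sufficient conditions for a map from a compact subset of $\mathbb R^k$, $k\le n$, to have a horizontal $C^1$ extension; see [Z, Section 1]. Zimmerman [Z] answered the question for $k=1$ by characterizing the extendable jets. Speight [Sp] proved the corresponding Lusin theorem for curves.

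The theory for curves has since been developed in several directions:

- pliable Carnot groups, by Juillet and Sigalotti [JS];
- $C^m$ curves, by Pinamonti, Speight and Zimmerman [PSZ1];
- $C^{m,\omega}$ curves, by Speight and Zimmerman [SZ];
- $C^\infty$ curves and finiteness principles [PSZ2];
- $C^m$ curves in free groups of step two, by Shibahara [Sh];
- $C^1$ curves without prescribed derivatives, by Drake, Israel and Zimmerman [DIZ].

To my knowledge, the question has remained open for all $2\le k\le n$. In this range Lipschitz maps have Lipschitz extensions, by work of Gromov [G] and Wenger and Young [WY]. Lipschitz maps are also dense in the Sobolev spaces, by DeJarnette, Hajłasz, Lukyanenko and Tyson [DHLT]. Lipschitz extension fails for $k>n$, by Balogh and Fässler [BF].

Mattila, Serapioni and Serra Cassano [MSS] pointed out that a Whitney theorem would help to identify two definitions of low-dimensional rectifiability in $\mathbb H^n$. Their equivalence is recorded as open in Mattila's survey [M].

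### New results

Except in Proposition 7.1, we assume throughout that $1\le k\le n$. For $f=(z,t)$ define the area discrepancy
$$\mathcal A(a,b)=t(b)-t(a)-\tfrac12\Omega(z(a),z(b)).$$

**Theorem A.** *A jet $(f,L)$ on a closed set $K\subset\mathbb R^k$ has an extension if and only if $L$ is continuous and*
$$z(b)-z(a)-L_a(b-a)=o(|b-a|),\qquad \mathcal A(a,b)=o(|b-a|^2)\tag{1.1}$$
*as $|b-a|\to0$, uniformly on compact subsets of $K$. If $K$ is compact, the extension can be chosen $C^\infty$ off $K$.*

Condition (1.1) is equivalent to $d(f(b),A_a(b))=o(|b-a|)$. Thus $(\mathbb R^k,\mathbb H^n)$ has the $C^1_H$ extension property of [JS].

For the quantitative version, give $\mathcal I$ its natural metric as a space of homomorphisms:
$$\varrho(L,L')=\max_{|v|=1}d\big((Lv,0),(L'v,0)\big)=\max_{|v|=1}\max\Big\{|Lv-L'v|,\ \big|\tfrac12\Omega(Lv,L'v)\big|^{1/2}\Big\}.$$
A *modulus* is a continuous nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Put
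$$[F]_\omega=\sup_{x\ne x'}\frac{\varrho(D_HF(x),D_HF(x'))}{\omega(|x-x'|)}.$$

**Theorem B.** *Let $(f,L)$ be a jet on a nonempty closed set $K\subset\mathbb R^k$.*

*(1) Let $\omega$ be a modulus with $\omega(r)/\sqrt r$ nonincreasing. Let $M\in[0,\infty]$ be the least constant such that*
$$d(A_a(x),A_b(x))\le M\,r\,\omega(r),\qquad r=|x-a|+|x-b|,\tag{1.2}$$
*for all $a,b\in K$ and $x\in\mathbb R^k$. Every extension satisfies $[F]_\omega\ge M/2$. If $M<\infty$, there is an extension, smooth off $K$, with $[F]_\omega\le C(n)M$.*

*(2) Let $K$ be compact and let $\sigma$ be a concave modulus. Suppose that for all $a,b\in K$, with $r=|a-b|$,*
$$|L_a-L_b|\le\sigma(r),\qquad |z(b)-z(a)-L_a(b-a)|\le r\sigma(r),\qquad |\mathcal A(a,b)|\le r^2\sigma(r).$$
*Then there is an extension, smooth off $K$, and a constant $C$ such that $|D_HF(x)-D_HF(x')|\le C\sqrt{\sigma(|x-x'|)}$. The square root cannot be improved.*

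**Theorem C.** *(1) Let $f:\mathbb R^k\to\mathbb H^n$ be Lipschitz and $\varepsilon>0$. There is a horizontal $C^1$ map $F$ with $|\{F\ne f\}|<\varepsilon$.*

*(2) A subset of $\mathbb H^n$ is covered, up to an $\mathcal H^k_d$-null set, by countably many Lipschitz images of subsets of $\mathbb R^k$ if and only if it is so covered by countably many embedded horizontal $C^1$ submanifolds of dimension $k$.*

The submanifolds in (2) are the low-dimensional $\mathbb H$-regular surfaces of [FSS].

**Theorem D.** *Let $f:\mathbb R^k\to\mathbb H^n$ be $\lambda$-Lipschitz. There are horizontal $C^\infty$ maps $F_r$, $0<r<1$, with*
$$\sup d(F_r,f)\le C(n)\lambda r,\qquad \operatorname{Lip}F_r\le C(n)\lambda,$$
*such that $D_HF_r\to D_Hf$ almost everywhere as $r\to0$. The convergence is locally uniform on every open set where $f$ is $C^1$.*

Corollary 6.1 deduces the density of smooth horizontal maps among $C^1$ and Sobolev horizontal maps.

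### Method

The starting point is the perturbation scheme of Speight and Zimmerman [SZ, Section 4], which refines that of [PSZ1]. They first extend without regard to horizontality. On each complementary interval they then remove an area error of size $s^2$ by a perturbation of size $s$. If the curve moves too slowly, they give one coordinate an artificial velocity and then adjust the conjugate coordinate, in which the equation is linear.

For $k\ge2$ the error is the $1$-form $F^*\theta$ rather than a number, and the regions to be corrected overlap. We replace velocity by quantitative *lightness*: paths of definite size have images of definite size. This is a single-scale relative of the Lipschitz light maps of Cheeger and Kleiner [CK].

In suitable coordinates $\theta=du-p\cdot dq$. If the map $q$ is light, there are cutoff functions $\chi$ with $d\chi=\psi\cdot dq$, even where $Dq$ degenerates. The identity
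$$d(\chi u)-(\chi p+u\psi)\cdot dq=\chi\,(du-p\cdot dq)\tag{1.3}$$
then removes the error where $\chi=0$ and creates no new error. A generic contact shear, in the spirit of general position arguments in dimension theory, transfers lightness from $(q,p)$ to $q$. This is where $k\le n$ is needed.

## 2. Preliminaries

Balls are closed, and $\lambda B$ is the ball concentric with $B$ with $\lambda$ times its radius. A *model* with *slope* $L\in\mathcal I$ is a map $A(x)=g\cdot(Lx,0)$ with $g\in\mathbb H^n$. Models are horizontal and satisfy $A(x+v)=A(x)(Lv,0)$.

Let $A,A'$ be models with slopes $L,L'$, and write $A(b)^{-1}A'(b)=(e,\tau)$. The group law gives
$$A(b+v)^{-1}A'(b+v)=\Big(e+(L'-L)v,\ \tau+\tfrac12\Omega(e,Lv+L'v)-\tfrac12\Omega(Lv,L'v)\Big).\tag{2.1}$$
Evaluating at $0$, $v$ and $-v$, with $|v|=r$, we obtain
$$\varrho(L,L')\le\frac2r\,\sup_{B(b,r)}d(A,A').\tag{2.2}$$
For a jet we have $A_a(b)^{-1}f(b)=(e,\tau)$ with
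$$e=z(b)-z(a)-L_a(b-a),\qquad \tau=\mathcal A(a,b)-\tfrac12\Omega(L_a(b-a),e).\tag{2.3}$$
This proves the equivalence stated after Theorem A.

**Lemma 2.1.** *Let $F$ be a horizontal $C^1$ map on an open subset of $\mathbb R^k$. Then $D_HF\in\mathcal I$ everywhere. If $L\in\mathcal I$ and $\varrho(D_HF,L)\le\eta$ on a segment $[a,b]$, then*
$$d\big(F(b),\,F(a)(L(b-a),0)\big)\le2\eta|b-a|.$$
*In particular, $d(F(a),F(b))\le2|b-a|\sup_{[a,b]}|D_HF|$.*

*Proof.* Write $F=(z,t)$. Mollifying $z$ shows that the distributional exterior derivative of $\frac12\Omega(z,dz)$ is $z^*\Omega$. Since $\frac12\Omega(z,dz)=dt$, we get $z^*\Omega=0$.

Let $v=(b-a)/|b-a|$ and write $F(a+sv)=F(a)(sLv,0)(e(s),\tau(s))$. Then $e(0)=0$ and $\tau(0)=0$, and horizontality gives
$$\tau'=\Omega(e,Lv)+\tfrac12\Omega(e,e').$$
By hypothesis $|e'|\le\eta$ and $|\Omega(e',Lv)|\le2\eta^2$. Hence $|e|\le\eta s$ and $|\tau|\le\frac54\eta^2s^2$. For the last assertion take $L=0$. ∎

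We also use the coordinates $(q,p,u)$, where $u=t+\frac12p\cdot q$. In these coordinates
$$\theta=du-p\cdot dq,\qquad (q_0,0,0)\cdot(q,p,u)=(q_0+q,p,u).$$
For a polynomial $h$ on $\mathbb R^n$ define the *shear*
$$S_h(q,p,u)=\big(q+\nabla h(p),\ p,\ u+p\cdot\nabla h(p)-h(p)\big).$$
Then $S_h^*\theta=\theta$ and $S_h^{-1}=S_{-h}$, and $S_h$ commutes with translations in $q$.

## 3. Two lemmas on light maps

Let $\mathbb B=\{y\in\mathbb R^k:|y|\le4\}$. Let $\mathcal P$ be the space of polynomials on $\mathbb R^n$ of degree at most $2n+1$, with a fixed norm. A *continuum* is a nonempty compact connected set. The diameter of a path is the diameter of its image.

For a linear map $\Lambda:\mathbb R^k\to\mathbb R^n$ put $R_\Lambda=(I+\Lambda\Lambda^T)^{-1/2}$. Then
$$(R_\Lambda\Lambda)(R_\Lambda\Lambda)^T+R_\Lambda^2=I,$$
so $|R_\Lambda|\le1$ and $|R_\Lambda\Lambda|\le1$. It is essential that the constant in the next lemma does not depend on $\Lambda$.

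**Lemma 3.1 (generic shear).** *Given $M,\kappa,\tau>0$, there is $c=c(n,M,\kappa,\tau)>0$ with the following property. Let $\Lambda:\mathbb R^k\to\mathbb R^n$ be linear, and let $w,p:\mathbb B\to\mathbb R^n$ be $M$-Lipschitz and bounded by $M$. Then there is $h\in\mathcal P$ with $|h|\le\tau$ such that*
$$Q(y)=R_\Lambda\big(\Lambda y+w(y)+\nabla h(p(y))\big)$$
*satisfies $\operatorname{diam}Q(E)\ge c$ for every continuum $E\subset\mathbb B$ with $\operatorname{diam}p(E)\ge\kappa$.*

*Proof.* Suppose that data $(\Lambda_\nu,w_\nu,p_\nu)$ violate the conclusion with $c=1/\nu$. Pass to a subsequence along which $R_{\Lambda_\nu}\to R$, $R_{\Lambda_\nu}\Lambda_\nu\to P$, and $w_\nu\to w$, $p_\nu\to p$ uniformly. Then $R$ is symmetric, $PP^T+R^2=I$, and $w,p$ are Lipschitz. Put
$$Q_h(y)=Py+R\big(w(y)+\nabla h(p(y))\big).$$
Call $h\in\mathcal P$ *bad* if there is a continuum $E\subset\mathbb B$ on which $Q_h$ is constant and $p$ is not.

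Every $h$ with $|h|\le\tau$ is bad. Indeed, for each $\nu$ some continuum witnesses the failure of the conclusion for this $h$, and a subsequential Hausdorff limit of these continua is a continuum with the required properties. We reach a contradiction by showing that the bad polynomials form a null set.

*Reduction to finitely many points.* Let $\pi$ be the orthogonal projection onto $\ker R$, and let $\ell=\dim\ker R$. Then $\pi R=0$ and $(\pi P)(\pi P)^T=\pi$. So $V=\ker(\pi P)$ has dimension $k-\ell$. Use orthonormal coordinates $y=(y',y'')\in V^\perp\times V$.

Let $h$ be bad, with continuum $E$. Since $\pi Q_h(y)=\pi Py$, the coordinate $y'$ is constant on $E$. In particular $\ell<k$.

Let $H$ be the set of points for which at least one coordinate of $y''$ is rational. Then $E\cap H$ is dense in $E$. To see this, surround the $y''$-coordinate of a given point of $E$ by a small open box with rational faces. Since $E$ is connected and is not a point, its projection to $V$ meets the boundary of the box.

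The set $p(E)$ is connected and is not a point, so its dense subset $p(E\cap H)$ is infinite. Hence there are $y_0,\dots,y_n\in E\cap H$ with distinct images under $p$.

Let $T$ be the set of all tuples $\mathbf y=(y_0,\dots,y_n)\in(\mathbb B\cap H)^{n+1}$ with a common $y'$-coordinate and distinct images under $p$. It does not depend on $h$. It lies in countably many affine spaces of dimension
$$\ell+(n+1)(k-\ell-1)\le\ell+(n+1)(n-\ell-1)=n(n-\ell)-1.\tag{3.1}$$
We have shown that every bad $h$ satisfies $Q_h(y_0)=\dots=Q_h(y_n)$ for some $\mathbf y\in T$.

*Dimension count.* For $\mathbf y\in T$ we have $P(y_a-y_0)\in\ker\pi=\operatorname{ran}R$. So these equations have the form $\Phi_{\mathbf y}h=b(\mathbf y)$ in $(\operatorname{ran}R)^n$, where
$$\Phi_{\mathbf y}h=\Big(R\big[\nabla h(p(y_a))-\nabla h(p(y_0))\big]\Big)_{a=1}^n.$$
Both $\Phi_{\mathbf y}$ and $b(\mathbf y)$ are Lipschitz in $\mathbf y$.

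The linear map $\Phi_{\mathbf y}:\mathcal P\to(\operatorname{ran}R)^n$ is onto. Indeed, for distinct $\xi_0,\dots,\xi_n$ and any $v$, the polynomial
$$\big(v\cdot(\xi-\xi_a)\big)\prod_{j\ne a}|\xi-\xi_j|^2$$
has gradient zero at each $\xi_j$, $j\ne a$, and gradient a positive multiple of $v$ at $\xi_a$.

Near any tuple of $T$ we can therefore fix a splitting $\mathcal P=\mathcal P_1\oplus\mathcal P_2$ with $\dim\mathcal P_1=n(n-\ell)$ and $\Phi_{\mathbf y}|_{\mathcal P_1}$ invertible. The solutions are
$$h=h_2+(\Phi_{\mathbf y}|_{\mathcal P_1})^{-1}\big(b(\mathbf y)-\Phi_{\mathbf y}h_2\big),\qquad h_2\in\mathcal P_2,$$
and they depend in a locally Lipschitz way on $(\mathbf y,h_2)$. Countably many such neighbourhoods cover $T$. By (3.1), the bad polynomials lie in countably many Lipschitz images of subsets of $\mathbb R^{\dim\mathcal P-1}$. So they form a null set. ∎

**Lemma 3.2 (cutoff).** *Let $Q:\mathbb B\to\mathbb R^n$ be smooth. Suppose that $\operatorname{diam}Q(\gamma)\ge c>0$ for every path $\gamma$ in $\mathbb B$ of diameter at least $1$. Then there are smooth maps $\chi:\mathbb B\to\mathbb R$ and $\psi:\mathbb B\to\mathbb R^n$ such that*
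$$d\chi=\psi\cdot dQ,\qquad \chi=0\ \text{ for }|y|\le1,\qquad \chi=1,\ \psi=0\ \text{ for }|y|\ge2.$$
*Their $C^m$ norms are bounded in terms of $n,m,c$ and $\|Q\|_{C^m}$.*

*Proof.* Take a smooth partition of unity $\{\phi_\alpha\}$ on $\mathbb R^n$ with $|D^m\phi_\alpha|\le C(n,m)c^{-m}$. Choose it so that each $\phi_\alpha$ is compactly supported in an open cube $W_\alpha$ of diameter $c/2$, and these cubes have bounded overlap.

The components of $Q^{-1}(W_\alpha)$ are relatively open in $\mathbb B$ and path connected. Every path in such a component has diameter less than $1$. Let $Z_\alpha$ be the union of the components that meet $\{|y|\le1\}$. Then $Z_\alpha\subset\{|y|<2\}$. Define
$$\chi=1-\sum_\alpha\mathbf 1_{Z_\alpha}\,\phi_\alpha\circ Q,\qquad \psi=-\sum_\alpha\mathbf 1_{Z_\alpha}\,(\nabla\phi_\alpha)\circ Q.$$

The relatively open sets $Q^{-1}(W_\alpha)$ and $\mathbb B\setminus Q^{-1}(\operatorname{supp}\phi_\alpha)$ cover $\mathbb B$. On the first, $\mathbf 1_{Z_\alpha}$ is locally constant. On the second, the terms with index $\alpha$ vanish. This gives smoothness, the identity $d\chi=\psi\cdot dQ$, and the bounds.

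If $|y|\le1$ and $\phi_\alpha(Q(y))\ne0$, then $y\in Z_\alpha$. Hence $\chi(y)=0$ for $|y|\le1$. ∎

## 4. The gluing theorem

Let $U\subset\mathbb R^k$ be an open set that is the union of countably many balls $B_i=B(x_i,r_i)$ with $4B_i\subset U$. Write $i\sim j$ if $4B_i\cap4B_j\ne\emptyset$. Suppose we are given numbers $s_i>0$, models $A_i$ with slopes $L_i$, and an integer $N$ such that:

- **(G1)** for each $i$ there are at most $N$ indices $j\sim i$;
- **(G2)** if $i\sim j$, then $r_j\le Nr_i$ and $s_j\le Ns_i$;
- **(G3)** if $i\sim j$, then $d(A_i(x),A_j(x))\le Ns_i$ for all $x\in4B_i$.

For a map $F:U\to\mathbb H^n$ define its normalized deviation from $A_i$ by
$$F^{[i]}(y)=\delta_{1/s_i}\big(A_i(x)^{-1}F(x)\big),\qquad x=x_i+r_iy,\quad y\in\mathbb B.$$

**Theorem 4.1.** *There is a horizontal $C^\infty$ map $F:U\to\mathbb H^n$ with $\|F^{[i]}\|_{C^m(\mathbb B)}\le C(n,N,m)$ for all $i$ and $m$. Moreover, with $C=C(n,N)$, for all $x,x'\in4B_i$,*
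$$d(F(x),A_i(x))\le Cs_i,\qquad \varrho(D_HF(x),L_i)\le C\frac{s_i}{r_i},\tag{4.1}$$
$$\varrho(D_HF(x),D_HF(x'))\le C\frac{s_i}{r_i}\Big(\frac{|x-x'|}{r_i}\Big)^{1/2}.\tag{4.2}$$

*Proof.* All constants depend only on $n$ and $N$, and also on $m$ in the case of $C^m$ norms. A function on $\mathbb B$ is *smoothly bounded* if each of its $C^m$ norms is bounded by such a constant. A smooth map $F:U\to\mathbb H^n$, not necessarily horizontal, is *controlled* if all the $F^{[i]}$ are smoothly bounded. We will modify a controlled map $2N$ times, and the constants may change each time.

### Step 0. Set-up

*Colours.* By (G1), the family $\{4B_i\}$ is locally finite in $U$. Colour the indices greedily with $N$ colours so that balls $4B_i$ of the same colour are disjoint.

*Changing balls.* Let $i\sim j$. By (2.1), $A_j^{[i]}$ is a polynomial map of degree at most two. It is bounded on $\mathbb B$ by (G3), so it is smoothly bounded. Also
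$$F^{[i]}(y)=A_j^{[i]}(y)\cdot\delta_{s_j/s_i}F^{[j]}(\tilde y)\qquad\text{when }x_i+r_iy=x_j+r_j\tilde y.$$
Together with (G2), this gives the following principle.

> $(*)$ Suppose a controlled map is modified inside the balls $3B_j$ of one colour, and the new $F^{[j]}$ are smoothly bounded for those $j$. Then the new map is controlled.

*Norms.* Define a norm on $\mathbb R^{2n}$ by
$$|v|_i=\min\big\{(|a|^2+|b|^2)^{1/2}:\ v=r_iL_ia+s_ib,\ a\in\mathbb R^k,\ b\in\mathbb R^{2n}\big\},$$
and write $\operatorname{diam}_i$ for the corresponding diameter. If $i\sim j$, then $r_i|L_i-L_j|\le Cs_i$ by (2.2) and (G3). With (G2), this gives a constant $C_1\ge1$ such that
$$C_1^{-1}|v|_i\le|v|_j\le C_1|v|_i\qquad(i\sim j).\tag{4.3}$$

*Adapted coordinates.* Fix $j$. The range of $L_j$ is isotropic, so some orthogonal $\Omega$-preserving map $O$ sends it into $\{p=0\}$. The map $O$ acts on $\mathbb H^n$ by $(z,t)\mapsto(Oz,t)$, an isometric automorphism that preserves $\theta$. Write $(r_j/s_j)OL_j=(\Lambda,0)$ and $R=R_\Lambda$. Put
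$$\hat F(y)=O\,\delta_{1/s_j}\big(A_j(x_j)^{-1}F(x_j+r_jy)\big)=(\Lambda y,0,0)\cdot OF^{[j]}(y).$$
In the coordinates $(q,p,u)$ this reads
$$\hat F=(q,p,u)=(\Lambda y+w,\ p,\ u),$$
where $(w,p,u)$ are the coordinates of $OF^{[j]}$. We use three facts.

- $F^{[j]}$ is smoothly bounded if and only if $(w,p,u)$ is.
- $\hat F^*\theta$ is $s_j^{-2}$ times the pullback of $F^*\theta$ under $y\mapsto x_j+r_jy$.
- If $Ov/s_j=(v_1,v_2)$, then $|v|_j^2=|Rv_1|^2+|v_2|^2$. This is the formula for the least-norm solution of $\Lambda a+b=v_1$.

Identify paths in $4B_j$ with paths in $\mathbb B$. For $F=(z,t)$, the third fact gives
$$\operatorname{diam}_j z(\gamma)=\operatorname{diam}\,(Rq,p)(\gamma).\tag{4.4}$$

*Lightness.* An *$i$-path* is a path in $4B_i$ of diameter exactly $r_i/N$. Call $F=(z,t)$ *light* if there is a constant $c=c(n,N)>0$ such that $\operatorname{diam}_iz(\gamma)\ge c$ for every $i$ and every $i$-path $\gamma$. By (G2), if an $i$-path $\gamma$ meets $4B_j$, then $i\sim j$ and
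$$r_j/N^2\le\operatorname{diam}\gamma\le r_j.\tag{4.5}$$

### Step 1. A controlled map

By (G1) and (G2) there is a smooth partition of unity $\{\varphi_j\}$ on $U$ with $\operatorname{supp}\varphi_j\subset2B_j$ and $|D^m\varphi_j|\le Cr_j^{-m}$. Put $F=\sum_j\varphi_jA_j$, the sum being taken in the coordinates $(z,t)$. Left translations and dilations are affine in these coordinates, so
$$F^{[i]}(y)=\sum_{j\sim i}\varphi_j(x_i+r_iy)\,A_j^{[i]}(y).$$
Hence $F$ is controlled.

### Step 2. A controlled light map

We arrange the following property for every $j$, one colour at a time:
$$\operatorname{diam}_jz(\gamma)\ge c\quad\text{for every path }\gamma\subset2B_j\text{ with }\operatorname{diam}\gamma\ge r_j/N^2.\tag{4.6}$$
Suppose $F$ is controlled and (4.6) holds, with some constant $c$, for the colours already treated. At the start take $c=1$.

Fix a smooth function $\zeta$ that equals $1$ on $\{|y|\le2\}$ and is supported in $\{|y|<3\}$. Let $\iota:\mathbb R^k\to\mathbb R^n$ be the standard inclusion. For each $j$ of the next colour, pass to adapted coordinates. Apply Lemma 3.1 to $\Lambda$, $w$, and $\iota$ in place of $p$, with $\kappa=N^{-2}$ and a constant $\tau\le1$ chosen below. With the resulting $h$, replace $\hat F$ by
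$$\big(\Lambda y+w+\zeta\,(\nabla h)\circ\iota,\ p,\ u\big).$$

The new map is controlled by $(*)$. By Lemma 3.1 and (4.4), it satisfies (4.6) for the present colour, with a new constant.

On any ball $4B_i$, the value of $z$ has changed by at most $C\tau$ in the norm $|\cdot|_i$, by (4.3). Here $C$ does not depend on $\tau$. Choose $\tau$ so that $C\tau\le c/4$. Then (4.6) persists for the earlier colours, with constant $c/2$.

After $N$ rounds, (4.6) holds for all $j$. Every $i$-path meets some $B_j$. By (4.5) it then lies in $2B_j$, and (4.6) applies to it. By (4.3), $F$ is light.

### Step 3. Removing the contact error

**Claim.** *Let $F$ be controlled and light, and fix a colour. There is a controlled light map $\tilde F$ such that $\tilde F^*\theta$ vanishes on every $B_j$ of that colour and at every point where $F^*\theta$ vanishes.*

Let $c$ be the lightness constant of $F$, and put $c_1=c/C_1$. Fix $j$ of the given colour and use adapted coordinates.

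*Choice of a shear.* We find a constant $c_2>0$ and $h\in\mathcal P$ with $|h|\le1$ such that $Q=R(q+\nabla h(p))$ satisfies
$$\operatorname{diam}\,(Rq,p)(\gamma)\ge c_1\ \Longrightarrow\ \operatorname{diam}Q(\gamma)\ge c_2\tag{4.7}$$
for every path $\gamma$ in $\mathbb B$.

Since $p$ is bounded, there is a constant $C_2$ such that $\nabla h$ is $C_2$-Lipschitz on $p(\mathbb B)$ whenever $|h|\le1$. Take $h$ from Lemma 3.1 with $\kappa=c_1/(2+2C_2)$ and $\tau=1$. If $\operatorname{diam}p(\gamma)\ge\kappa$, that lemma gives the lower bound. Otherwise
$$\operatorname{diam}Q(\gamma)\ge\operatorname{diam}(Rq)(\gamma)-C_2\kappa\ge c_1-\kappa-C_2\kappa=c_1/2.$$
This proves (4.7).

*The correction.* The map $Q=R\Lambda y+R(w+\nabla h(p))$ is smoothly bounded, because $|R\Lambda|\le1$ and $|R|\le1$. Every path in $\mathbb B$ of diameter at least $1$ has a subpath of diameter $1/N$, which corresponds to a $j$-path. By lightness, (4.4) and (4.7), Lemma 3.2 applies to $Q$. It gives smoothly bounded $\chi$ and $\psi$.

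Write $S_h\circ\hat F=(\bar q,p,\bar u)$. Then $Q=R\bar q$, so $d\chi=(R\psi)\cdot d\bar q$. Define $\tilde F$ on $4B_j$ by declaring its expression in adapted coordinates to be
$$(\tilde q,\tilde p,\tilde u)=S_{-h}\big(\bar q,\ \chi p+\bar u\,R\psi,\ \chi\bar u\big).\tag{4.8}$$
This equals $\hat F$ for $|y|\ge2$. Do this for every $j$ of the given colour and put $\tilde F=F$ elsewhere. The result is a smooth map on $U$.

*The error.* Shears preserve $\theta$. So, as in (1.3),
$$d\tilde u-\tilde p\cdot d\tilde q=d(\chi\bar u)-(\chi p+\bar uR\psi)\cdot d\bar q=\chi\,(d\bar u-p\cdot d\bar q)=\chi\,\hat F^*\theta.$$
This gives both vanishing assertions.

*Control.* Shears commute with translations in $q$, so
$$(\tilde q-\Lambda y,\ \tilde p,\ \tilde u)=S_{-h}\big(w+\nabla h(p),\ \chi p+\bar uR\psi,\ \chi\bar u\big),\qquad \bar u=u+p\cdot\nabla h(p)-h(p).$$
The right side is smoothly bounded. By $(*)$, $\tilde F$ is controlled.

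*Lightness.* Write $\tilde F=(\tilde z,\tilde t)$, and let $\gamma$ be an $i$-path. If $\gamma$ meets no ball $2B_j$ of the given colour, then $\tilde F=F$ on $\gamma$.

Suppose it meets such a ball $2B_j$. Then $\gamma\subset3B_j$ by (4.5), and $\operatorname{diam}_jz(\gamma)\ge c_1$ by (4.3). Hence $\operatorname{diam}Q(\gamma)\ge c_2$ by (4.7). By (4.8),
$$Q=R\tilde q+R\nabla h(\tilde p).$$
Since $\tilde p$ is bounded, $Q$ is a $C$-Lipschitz function of $(R\tilde q,\tilde p)$. By (4.4) and (4.3),
$$\operatorname{diam}_i\tilde z(\gamma)\ge c_2/(CC_1).$$
This proves the Claim.

Apply the Claim once for each colour, starting with the map of Step 2. The balls $B_j$ cover $U$, so the result is a controlled horizontal map $F$.

### Step 4. The estimates

The first estimate in (4.1) is the $C^0$ bound on $F^{[i]}$. For the others, use coordinates adapted to $i$. Write
$$D_H\hat F(y)=\hat L+X(y),\qquad \hat L=(\Lambda,0),\quad X=(Dw,Dp).$$
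The map $X$ is smoothly bounded. Horizontality says that $du=p\cdot(\Lambda\,dy+dw)$. So $\Lambda^Tp=\nabla u-(Dw)^Tp$ is smoothly bounded. For $|v|=1$, the same is then true of
$$\Omega(\hat Lv,X(y)v)=-v\cdot D(\Lambda^Tp)(y)\,v.$$
This gives $\varrho(D_H\hat F(y),\hat L)\le C$. It also gives
$$\big|\Omega(D_H\hat F(y)v,D_H\hat F(y')v)\big|=\big|\Omega\big(\hat Lv+X(y)v,\ (X(y')-X(y))v\big)\big|\le C|y-y'|.$$
Hence $\varrho(D_H\hat F(y),D_H\hat F(y'))\le C|y-y'|^{1/2}$.

Finally, $D_HF(x)=(s_i/r_i)O^{-1}D_H\hat F(y)$, and $\varrho$ is $O$-invariant and homogeneous of degree one. This proves (4.1) and (4.2). ∎

## 5. The extension theorems

### Proof of Theorem B(1)

If $F$ is an extension, Lemma 2.1 gives $d(F(x),A_a(x))\le2[F]_\omega|x-a|\,\omega(|x-a|)$. The triangle inequality then gives $M\le2[F]_\omega$.

Conversely, suppose $M<\infty$. If $M=0$, all the $A_a$ coincide, and this model is an extension. Otherwise replace $\omega$ by $M\omega$, so that $M=1$. We use repeatedly that $\omega(\lambda r)\le\sqrt\lambda\,\omega(r)$ for $\lambda\ge1$. By (1.2) and (2.2),
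$$\varrho(L_a,L_b)\le C\omega(|a-b|)\qquad(a,b\in K).\tag{5.1}$$

*Construction.* Let $U=\mathbb R^k\setminus K$. Choose a maximal disjoint family of balls $B(x_i,\operatorname{dist}(x_i,K)/50)$ with $x_i\in U$. Put $r_i=\operatorname{dist}(x_i,K)/10$ and $B_i=B(x_i,r_i)$. By maximality the $B_i$ cover $U$. On $4B_i$ we have $6r_i\le\operatorname{dist}(\cdot,K)\le14r_i$. Thus $r_j\le\frac73r_i$ when $i\sim j$, and (G1) follows by comparing volumes.

Let $a_i\in K$ be a point nearest to $x_i$, and put
$$A_i=A_{a_i},\qquad s_i=r_i\,\omega(r_i).$$
If $i\sim j$ and $x\in4B_i$, then $|x-a_i|+|x-a_j|\le Cr_i$. Hence (G2) and (G3) hold with $N=N(n)$. Let $F$ be given by Theorem 4.1 on $U$, and put $F=f$ on $K$. Put $\mathcal L=D_HF$ on $U$ and $\mathcal L=L$ on $K$.

*Regularity at $K$.* For all $a\in K$ and $x\in\mathbb R^k$,
$$d(F(x),A_a(x))\le C|x-a|\,\omega(|x-a|),\qquad \varrho(\mathcal L(x),L_a)\le C\omega(|x-a|).\tag{5.2}$$
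For $x\in K$ this follows from (1.2) and (5.1). For $x\in B_i$ we have $r_i\le|x-a|$ and $|x-a_i|\le2|x-a|$. In that case combine (4.1) with (1.2) and (5.1) for the pair $a,a_i$.

The first estimate in (5.2) implies $F(x)-A_a(x)=o(|x-a|)$ in the Euclidean sense. So $F$ is differentiable at $a$, with the same derivative as the horizontal map $A_a$. Thus $F=(z,t)$ is differentiable everywhere, with $Dz=\mathcal L$ and $dt=\frac12\Omega(z,dz)$. The second estimate shows that $\mathcal L$ is continuous at points of $K$. So $F$ is a horizontal $C^1$ map extending the jet.

*The seminorm.* Let $x\ne x'$. If $x\in B_i$ and $x'\in4B_i$ for some $i$, then $|x-x'|\le5r_i$, and (4.2) gives
$$\varrho(\mathcal L(x),\mathcal L(x'))\le C\omega(r_i)\big(|x-x'|/r_i\big)^{1/2}\le C'\omega(|x-x'|).$$
Otherwise $\operatorname{dist}(x,K)\le4|x-x'|$. In that case apply (5.2) to $x$ and to $x'$, with $a\in K$ nearest to $x$. Hence $[F]_\omega\le C(n)$. ∎

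### Proof of Theorem B(2)

Let $\lambda=\max_K|L|$. Fix $a,b\in K$ and $x\in\mathbb R^k$. Put $r=|x-a|+|x-b|$ and $\sigma_0=\sigma(|a-b|)$. Use (2.1) and (2.3) with $v=x-b$, together with $\Omega(L_av,L_bv)=\Omega(L_av,(L_b-L_a)v)$. The two components of $A_a(x)^{-1}A_b(x)$ are then bounded by
$$2r\sigma_0\qquad\text{and}\qquad(1+2\lambda)r^2\sigma_0.$$
Since $\sigma_0\le\min\{\sigma(r),\sigma(\operatorname{diam}K)\}$, condition (1.2) holds with $\omega=\sqrt\sigma$ and a finite $M$. By concavity $\sigma(r)/r$ is nonincreasing, so part (1) applies.

For sharpness we adapt the example of [SZ, Theorem 1.2]. Let $K=\{0\}\cup\{2^{-j}e_1:j\ge0\}$, and put
$$z=0,\qquad L=0,\qquad t(a)=\tfrac18|a|^2\sigma(|a|).$$
Distinct points of $K$ satisfy $\max\{|a|,|b|\}\le2|a-b|$, so the hypotheses hold. Every extension has $D_HF(0)=0$. By Lemma 2.1 it also satisfies $\sup_{[0,re_1]}|D_HF|\ge\sqrt{\sigma(r)/32}$ for every $r=2^{-j}$. ∎

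### Proof of Theorem A

Necessity follows from Lemma 2.1, (2.3) and the continuity of $\varrho$.

For sufficiency, first let $K$ be compact. The hypotheses imply that $f$ is continuous. So the quantities
$$|L_a-L_b|,\qquad \frac{|z(b)-z(a)-L_a(b-a)|}{|b-a|},\qquad \frac{|\mathcal A(a,b)|}{|b-a|^2}$$
are bounded, and they tend to zero uniformly as $|b-a|\to0$. They are therefore at most $\sigma(|b-a|)$ for some concave modulus $\sigma$. Theorem B(2) gives an extension that is smooth off $K$.

Now let $K$ be closed. For each integer $j\ge1$, let $F_j$ extend the restriction of the jet to $K\cap\{\,||x|-j|\le\frac12\}$. Put $\Sigma_j=\{\,||x|-j|\le\frac14\}$. Enlarge the jet to the closed set $K'=K\cup\bigcup_j\Sigma_j$ by using the jet of $F_j$ on $\Sigma_j$.

Near each point of $K'$, the new jet agrees with the old jet or with the jet of a single $F_j$. The hypotheses of the theorem are local, so the new jet satisfies them.

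For $j\ge0$, let $G_j$ extend the restriction of the new jet to $K'\cap\{j\le|x|\le j+1\}$. Put $F=G_j$ on $\{j\le|x|\le j+1\}$. For $j\ge1$ we have $F=F_j$ on $\Sigma_j$, which is a neighbourhood of the sphere $|x|=j$. So $F$ is well defined and is the required extension. ∎

## 6. Approximation and rectifiability

This section uses three published results.

- **Lipschitz extension** [WY]. For $k\le n$, every $\lambda$-Lipschitz map from a subset of $\mathbb R^k$ to $\mathbb H^n$ extends to a $C(n)\lambda$-Lipschitz map on $\mathbb R^k$.
- **Pansu's theorem** [P]. If $f:\mathbb R^k\to\mathbb H^n$ is Lipschitz, then for almost every $a$ there is a model $A$, with slope $D_Hf(a)$, such that $d(f(x),A(x))=o(|x-a|)$.
- **A case of Kirchheim's area formula** [K]. A locally Lipschitz map from $\mathbb R^k$ to a metric space sends the set where its metric differential is a degenerate seminorm to an $\mathcal H^k$-null set.

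At a point $a$ as in Pansu's theorem, put
$$\mu_a(s)=\sup_{0<|x-a|\le s}\frac{d(f(x),A(x))}{|x-a|}.$$
Then $\mu_a(s)\to0$ as $s\to0$.

### Proof of Theorem C

(1) Apply the theorems of Lusin and Egorov in each open unit lattice cube, with summable errors. This gives a closed set $K$ with $|\mathbb R^k\setminus K|<\varepsilon$ on which $D_Hf$ is continuous and $\mu_a(s)\to0$ locally uniformly in $a$. Apply Theorem A to the jet $(f,D_Hf)$ on $K$.

(2) Lipschitz maps send Lebesgue null sets to $\mathcal H^k_d$-null sets. By Lipschitz extension and (1), every Lipschitz image of a subset of $\mathbb R^k$ is therefore covered, up to a null set, by the images of countably many horizontal $C^1$ maps $F$.

By Lemma 2.1, such a map is locally Lipschitz, and its metric differential at $x$ is $v\mapsto|D_HF(x)v|$. So the image of $\{\operatorname{rank}D_HF<k\}$ is null. The rest of $\mathbb R^k$ is a countable union of open sets on which $F$ is an embedding.

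Conversely, local parametrizations of horizontal $C^1$ submanifolds are locally Lipschitz, by Lemma 2.1. ∎

### Proof of Theorem D

We may assume $\lambda>0$, and after a dilation $\lambda=1$. For $i\in\mathbb Z^k$ let $x_i=ri/\sqrt k$ and $B_i=B(x_i,r)$. These balls cover $\mathbb R^k$. If $i\sim j$, then $|i-j|\le8\sqrt k$ and $4B_i\subset12B_j$. Define
$$e_i=\frac1r\inf_A\,\sup_{12B_i}d(f,A),\qquad \varepsilon_i=r+\sup_j2^{-|i-j|}e_j,\qquad s_i=r\varepsilon_i,$$
where the infimum is over all models. Constant models show that $e_i\le12$. Thus $e_i<\varepsilon_i\le13$ and $\varepsilon_j\le2^{|i-j|}\varepsilon_i$.

Choose models $A_i$ with $\sup_{12B_i}d(f,A_i)\le s_i$. Then (G1)–(G3) hold with $N=N(n)$. Let $F_r$ be the map given by Theorem 4.1.

By (4.1), $d(F_r,f)\le Cr$. Comparing $A_i$ with the constant model $f(x_i)$ in (2.2) gives $|L_i|\le C$. Hence $|D_HF_r|\le C$, and Lemma 2.1 gives the Lipschitz bound.

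Let $a$ be a point as in Pansu's theorem, and choose $i=i(r)$ with $a\in B_i$. If $|j-i|\le T$, then $12B_j\subset B(a,(T+13)r)$. So for every $T>0$,
$$\varepsilon_i\le r+12\cdot2^{-T}+(T+13)\,\mu_a\big((T+13)r\big).$$
Therefore $\varepsilon_{i(r)}\to0$ as $r\to0$. By (4.1) and (2.2),
$$|D_HF_r(a)-D_Hf(a)|\le C\big(\varepsilon_i+\mu_a(2r)\big)\longrightarrow0.$$

On an open set where $f$ is $C^1$ it is horizontal, by Pansu's theorem and continuity. There $\mu_a(s)\to0$ locally uniformly in $a$, by Lemma 2.1. So the convergence is locally uniform. ∎

### Density of smooth horizontal maps

Let $B\subset\mathbb R^k$ be a ball and let $1\le p<\infty$ be an exponent. As usual, a measurable map $f$ belongs to $W^{1,p}(B,\mathbb H^n)$ if the functions $d(g,f(\cdot))$, $g\in\mathbb H^n$, lie in $W^{1,p}(B)$ and their gradients are bounded by a single $G\in L^p(B)$. The $z$-component of $f$ then lies in $W^{1,p}$, and $D_Hf$ denotes its weak derivative.

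**Corollary 6.1.** *(1) Every horizontal $C^1$ map $\mathbb R^k\to\mathbb H^n$ is a limit in $C^1_{\rm loc}$ of horizontal $C^\infty$ maps.*

*(2) For every $f\in W^{1,p}(B,\mathbb H^n)$ there are horizontal $C^\infty$ maps $F_\nu$ with*
$$\int_B d(F_\nu,f)^p+|D_HF_\nu-D_Hf|^p\longrightarrow0.$$

*Proof.* (1) Precompose the map with the nearest-point projection onto a large ball and apply Theorem D. The derivatives of the $t$-components converge because $dt=\frac12\Omega(z,dz)$. Then let the ball grow.

(2) We first approximate by Lipschitz maps, using the truncation argument of [DHLT]. Extend $G$ by zero and let $\mathcal MG$ be its maximal function. Apply the pointwise Sobolev inequality to $d(g,f(\cdot))$ for $g$ in a countable dense set. After a null set is discarded, it shows that $f$ is $C\lambda$-Lipschitz on $E_\lambda=\{x\in B:\mathcal MG(x)\le\lambda\}$. The weak type estimate gives
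$$\lambda^p|B\setminus E_\lambda|\le C\int_{\{G>\lambda/2\}}G^p\longrightarrow0\qquad(\lambda\to\infty).$$

Let $f_\lambda$ be a $C\lambda$-Lipschitz extension of $f|_{E_\lambda}$. For large $\lambda$ we have $\|f_\lambda\|+|D_Hf_\lambda|\le C_f\lambda$ almost everywhere on $B$. Also $D_Hf_\lambda=D_Hf$ almost everywhere on $E_\lambda$. Hence $f_\lambda\to f$ in the stated sense. Now apply Theorem D and dominated convergence to each $f_\lambda$. ∎

## 7. The dimension restriction is necessary

Failure of Whitney extension for $k>n$ is expected from the Lipschitz case; see [BF] and the introduction of [JS]. The following example shows that the Lusin property fails as well.

**Proposition 7.1.** *Let $k>n$. There is a jet $(f,L)$ on a compact set $K\subset\mathbb R^k$ of positive measure such that $f$ is Lipschitz, $L$ is constant and (1.1) holds, but every horizontal $C^1$ map agrees with $f$ only on a null set.*

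*Proof.* Let $Z\subset[0,1]$ be compact, nowhere dense and of positive measure. For $s\in Z$ let $g(s)=\sum|J|^3$, the sum being over the components $J$ of $[0,1]\setminus Z$ to the left of $s$. Then $g$ is strictly increasing and $|g(s)-g(s')|\le|s-s'|^3$.

Let $K=[0,1]^n\times Z\times[0,1]^{k-n-1}$. Define $f$ by
$$q=(x_1,\dots,x_n),\qquad p=0,\qquad t=g(x_{n+1}),$$
and let $Lv=((v_1,\dots,v_n),0)$. Then $f$ is Lipschitz and (1.1) holds.

Suppose a horizontal $C^1$ map $F=(q,p,u)$ agrees with $f$ on a set $E\subset K$ of positive measure. At a density point of $E$ we have $Dq=(I,0)$. So this point has a neighbourhood $W$ on which $q$ is a submersion with connected fibres. Since $du=p\cdot dq$, the function $u$ is constant on these fibres.

On $E$ we have $u=g(x_{n+1})$, and $g$ is injective. So on $E\cap W$ the coordinate $x_{n+1}$ is determined by $x_1,\dots,x_n$. By Fubini's theorem $E\cap W$ is null. This contradicts the choice of a density point. ∎

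In particular, $(\mathbb R^k,\mathbb H^n)$ has the $C^1$ Whitney extension property if and only if $k\le n$.
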